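\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\claim}[1]{\medskip\noindent\emph{Claim #1.}}

\title{Self-similarity and Dimension of the Bers Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

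\begin{abstract}
We prove that the Bers boundary of Teichm\"uller space is asymptotically self-similar, with an exponential rate, at the fixed points of pseudo-Anosov mapping classes. This holds for every surface of finite type and answers a question of McMullen. For the once-punctured torus we also prove that every arc of the Bers boundary has Hausdorff dimension greater than one.
\end{abstract}

\section{Introduction}

Let $S$ be a hyperbolic surface of finite type. A \emph{quasi-Fuchsian group} is a quasiconformal deformation of a Fuchsian group uniformizing $S$. Its limit set cuts the Riemann sphere into two invariant disks, whose quotients are marked Riemann surfaces $X$ and $Y$. By a theorem of Bers, each pair $(X,Y)$ comes from exactly one group, up to conjugacy. Keeping $Y$ fixed and varying $X$ realizes the Teichm\"uller space of $S$ as a bounded domain in a complex vector space. The domain is called a \emph{Bers slice}, and its boundary is the \emph{Bers boundary}.

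This boundary is best understood for the once-punctured torus. There it is a Jordan curve \cite{min} with a dense set of inward cusps \cite{miy}, and it spirals at a dense set of points \cite{goo}. In higher genus, even the natural map between two Bers slices may fail to extend continuously to their boundaries \cite{kt}.

The iterates of a pseudo-Anosov mapping class push the whole slice towards one boundary point. McMullen compared this point with the Feigenbaum point of the Mandelbrot set, and asked whether the Bers boundary is self-similar there \cite[\S3.7 and Chapter 10]{mcm}. For the simplest mapping class of the punctured torus, the pictures in \cite{kswy} suggest a scaling factor close to $4.8$. The boundary is also conjectured to be fractal; see \cite{can2,miy2}. To our knowledge, both questions have remained open.

Our first result parallels work of Fagella and Henriksen \cite{fh}, whose notion of tight similarity we use. They relate a Herman ring to a Siegel disk by a quasiconformal map whose dilatation has thin support near the critical point. Thinness makes the map $C^{1+\alpha}$-conformal there, so it carries the self-similarity of one object to the other. In our setting, a change of $Y$ is a quasiconformal deformation whose support looks thin from the $X$-end of the hyperbolic $3$-manifold. We turn this into an estimate that is uniform in $X$. It shows that the natural map from a Bers slice to an exactly self-similar model is holomorphic at the fixed point, up to an exponentially small error. This is Theorem A. The same estimate prevents the boundary from becoming flat at small scales, which leads to Theorem B.

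Several of the ideas we use come from earlier work. McMullen \cite{mcm} proposed explaining the self-similarity by the dynamics on the representation variety, and proved exponential convergence of individual orbits for closed surfaces. For closed surfaces, Kapovich \cite{kap} proved that the relevant fixed point is hyperbolic. The use of $L^2$ estimates to make deformations decay goes back to Hodgson and Kerckhoff \cite{hk} and to Brock and Bromberg \cite{bb}. Combining hyperbolicity with the regularity of a holonomy is Lyubich's method at the Feigenbaum point \cite{lyu}; see \cite{dl} for Siegel parameters. Our final construction of a Cantor set is in the spirit of Bishop and Jones \cite{bj}.

\subsection{Setup and statement of results}

Let $T$ and $\bar T$ be the Teichm\"uller spaces of $S$ with its two orientations, and let $d\geq1$ be their complex dimension. Let $V$ be the complex manifold of conjugacy classes of non-elementary representations $\pi_1(S)\to PSL_2(\C)$ for which the punctures are parabolic. It has dimension $2d$. Simultaneous uniformization is an open holomorphic embedding $Q:T\times\bar T\to V$. Every mapping class $\varphi$ acts holomorphically on these spaces, and $Q(\varphi X,\varphi Y)=\varphi\, Q(X,Y)$.

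For $Y\in\bar T$, let $P(Y)\cong\C^d$ be the space of projective structures on $Y$ whose Schwarzian derivative, relative to the Fuchsian structure, is integrable. The group $Q(X,Y)$ determines such a structure $\beta_Y(X)$. The Bers slice is $B_Y=\beta_Y(T)$. For a pseudo-Anosov mapping class $\psi$, the limit
\[
 p(Y)=\lim_{n\to\infty}\beta_Y(\psi^{-n}X)\in\partial B_Y
\]
exists and does not depend on $X$ (see Section \ref{prelim}).

\begin{theoremA}
Let $\psi$ be pseudo-Anosov. There are a polynomial automorphism $A$ of $\C^d$ with $A^{-n}\to0$, and an injective holomorphic map $\beta_\infty:T\to\C^d$ with $\beta_\infty\circ\psi=A\circ\beta_\infty$, such that the following holds. For every $Y$ there are $\rho\in(0,1)$ and a holomorphic chart $\Theta:N\to\C^d$ of $P(Y)$, with $\Theta(p(Y))=0$, for which the maps
\[
 \beta_n=A^n\circ\Theta\circ\beta_Y\circ\psi^{-n}
\]
have the properties below. Here $R>0$ is arbitrary, $n$ is large depending on $R$, and $C$ is independent of $n$ and $X$.
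\begin{enumerate}[\rm (a)]
\item If one of $\beta_n(X)$ and $\beta_\infty(X)$ is defined and has norm at most $R$, then both are defined and $|\beta_n(X)-\beta_\infty(X)|\leq C\rho^n$.
\item Let $B_\infty=\beta_\infty(T)$, so that $A(\partial B_\infty)=\partial B_\infty$. Every point of norm less than $R$ in one of the sets $A^n\Theta(N\cap\partial B_Y)$ and $\partial B_\infty$ lies within $C\rho^n$ of the other set.
\end{enumerate}
\end{theoremA}

Thus the magnifications of $\partial B_Y$ converge to an exactly self-similar set, and this set is the same for all $Y$. In dimension one the chart $\Theta$ is not needed, and we can use the following notion from \cite{fh}.

\begin{definition}[Tight similarity]
Two closed subsets of $\C$ are \emph{tightly similar} at $0$, written $E\sim F$, if there are $C,\alpha>0$ such that every sufficiently small $z$ in either set lies within $C|z|^{1+\alpha}$ of the other.
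\end{definition}

\begin{corollary}\label{dimone}
If $d=1$, then $A(z)=\Lambda z$ with $|\Lambda|>1$. For every $Y$ there are $L\neq0$ and $\alpha>0$ such that
\[
 \beta_Y\circ\beta_\infty^{-1}(z)=p(Y)+Lz+O(|z|^{1+\alpha})\quad\text{as } z\to0 \text{ in } B_\infty,
\]
and
\[
 \partial B_Y-p(Y)\ \sim\ L\,\partial B_\infty\ \sim\ \Lambda\,(\partial B_Y-p(Y)).
\]
For the once-punctured torus and $\psi=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, the factor is $\Lambda=(5+\sqrt{21})/2=4.79\ldots$
\end{corollary}

\begin{theoremB}
For every Bers slice of the once-punctured torus, every nondegenerate arc of $\partial B_Y$ has Hausdorff dimension strictly greater than one.
\end{theoremB}

\begin{remark}
Theorem A settles the question of self-similarity in all dimensions. Theorem B concerns only the once-punctured torus, and we prove no dimension bound for $d>1$.
\end{remark}

\section{Preliminaries about surface groups and their deformations}\label{prelim}

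We use the same letter for a discrete faithful point of $V$ and for its quotient manifold $M=\HH^3/\Gamma$. We fix a Hermitian metric $|\cdot|$ on $V$. Positive constants $C$ and $c$ may change from line to line.

The spaces $P(Y)$ form a holomorphic bundle $\mathcal P\to\bar T$. The holonomy map $\hol:\mathcal P\to V$ is equivariant and locally biholomorphic \cite{hej,luo}, and $\hol(\beta_Y(X))=Q(X,Y)$. The sections $Y\mapsto\beta_Y(X)$ are holomorphic and, by Nehari's theorem, locally uniformly bounded. Hence, for $Y$ in a compact set,
\begin{equation}\label{nehari}
 \|\partial_YQ(X,Y)\|\leq C\quad\text{for all } X\in T.
\end{equation}

The next result is developed in \cite[Chapter 3]{mcm}. In the generality stated, it follows from Thurston's double limit theorem \cite{thu}, continuity of length \cite{bro} and the ending lamination theorem \cite{bcm}. Its last sentence follows from the covering theorem \cite{can}.

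\begin{theorem}\label{limits}
As $n,m\to\infty$, locally uniformly in $X$ and $Y$,
\[
 Q(\psi^{-n}X,Y)\to M_Y,\qquad Q(X,\psi^mY)\to M^X,\qquad Q(\psi^{-n}X,\psi^mY)\to M_\psi .
\]
The manifolds $M_Y$ and $M^X$ depend only on their conformal boundaries, which are $Y$ and $X$. The manifold $M_\psi$ is the infinite cyclic cover of the hyperbolic mapping torus of $\psi$. Any sequence of quasi-Fuchsian groups converging to $M_\psi$ in $V$ also converges to it geometrically.
\end{theorem}

Since $\hol$ is injective on the compact set $\overline{B_Y}$, the point $p(Y)$ exists. It depends holomorphically on $Y$, and $\hol(p(Y))=M_Y$. Moreover $\psi^nM_Y\to M_\psi$ and $\psi^{-n}M^X\to M_\psi$, locally uniformly.

Let $\g$ be the Lie algebra of holomorphic vector fields on the sphere. A point $x\in\HH^3$ determines a visual metric and a visual probability measure $\nu_x$ on the sphere, and hence an $L^2$ norm $|\cdot|_x$ on $\g$. This is the canonical metric on the flat bundle $E=(\HH^3\times\g)/\Gamma$.

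A tangent vector $w$ to $V$ at $M$ is the class of a cocycle $\cc:\Gamma\to\g$ that is a coboundary on each peripheral subgroup. A \emph{potential} of a cohomology class is a map $\sigma:\HH^3\to\g$, locally in $W^{1,2}$, with
\[
 \sigma(\gamma x)=\gamma_*\sigma(x)+\cc(\gamma)
\]
for some cocycle $\cc$ in the class. Then $d\sigma$ is a closed $E$-valued $1$-form on $M$. Conversely, every closed, locally square-integrable $E$-valued $1$-form is the differential of a potential of some class.

\begin{theorem}\label{gap}
There is a universal constant $C$ such that, on any complete oriented hyperbolic $3$-manifold, every closed $E$-valued $L^2$ form $\zeta$ of degree $1$ or $2$ can be written as $\zeta=d\xi$ with $\|\xi\|_2\leq C\|\zeta\|_2$.
\end{theorem}

Indeed, the Weitzenb\"ock formula of Matsushima and Murakami \cite{mm} gives a universal positive lower bound for the Laplacian $\Delta$ in these degrees (see also \cite{hk,mp}), and one takes $\xi=d^*\Delta^{-1}\zeta$.

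To compare $L^2$ norms with the metric of $V$ we need pieces of bounded geometry. Fix a compact core $S_0$ of $S$ with a Riemannian metric. Let $M^0$ be $M$ minus the standard horoball neighborhoods, of a fixed small size, of the cusps coming from punctures.

\begin{definition}[Collar]
An \emph{$L$-collar} is an embedding of pairs
\[
 e:(S_0\times[0,1],\,\partial S_0\times[0,1])\to(M^0,\partial M^0)
\]
which is a homotopy equivalence and is $L$-bilipschitz for the path metrics. It induces the representation $\varphi(M)$ for some mapping class $\varphi$, called its \emph{marking}. We write $|w|_e=|D\varphi(w)|$.
\end{definition}

A collar separates the two ends of $M^0$. The representation $\varphi(M)$ lies in a compact subset of $V$ that depends only on $L$. By the last sentence of Theorem \ref{limits}, all quasi-Fuchsian groups in some neighborhood of $M_\psi$ have an $L$-collar with the trivial marking, for a fixed $L$.

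\begin{lemma}\label{local}
Let $e$ be an $L$-collar and $w$ a tangent vector at $M$. With $C=C(L)$:
\begin{enumerate}[\rm (a)]
\item every potential $\sigma$ of $w$ satisfies $|w|_e\leq C\|d\sigma\|_{L^2(e)}$;
\item $w$ has a locally Lipschitz potential $\sigma$ with $d\sigma=0$ outside $M^0$ and $|d\sigma|\leq C|w|_e$ on the collar.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate $\Gamma$ so that a fundamental domain of the lifted collar contains the origin of $\HH^3$. Let $K$ be a connected union of finitely many of its translates, including those by a fixed generating set. The norms $|\cdot|_x$ for $x\in K$ are uniformly comparable.

For (a), subtract from $\sigma$ its mean over $K$, which changes $\cc$ by a coboundary. The Poincar\'e inequality then bounds $\sigma$ in $L^2(K)$, and hence bounds $\cc$ on the generators.

For (b), choose $\cc$ of size $O(|w|_e)$ on the generators. On each peripheral subgroup, $\cc$ is the coboundary of an element of $\g$ of size $O(|w|_e)$. Let $\sigma$ equal that element on the corresponding horoball. Extend it equivariantly, first to the collar by a fixed partition of unity, and then to the rest of $M$.
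\end{proof}

\section{Thin supports and the splitting of deformations}

Let $M=Q(X,Y)$. Every tangent vector at $M$ splits as $w=w_X+w_Y$, where $w_X$ changes only $X$ and $w_Y$ changes only $Y$. We show that this splitting cannot degenerate in the presence of a collar.

Let $\Omega_Y$ be the disk that covers $Y$. The vector $w_Y$ is induced by a bounded invariant Beltrami differential $\mu$ supported in $\Omega_Y$. If $Z$ is a continuous vector field with $\bar\partial Z=\mu$, then $Z-\gamma_*Z$ is a cocycle representing $w_Y$. Let $\sigma_Z(x)$ be the orthogonal projection of $Z$ to $\g$ in $L^2(\nu_x)$. This visual average is a smooth potential of $w_Y$.

\begin{lemma}\label{thin}
The form $d\sigma_Z$ is square-integrable on the $X$-end of $M$, and on every neighborhood of bounded radius of the convex core.
\end{lemma}

\begin{proof}
The value of $d\sigma_Z$ at $x$ is the integral of $Z$ against a smooth kernel, and it vanishes for $Z\in\g$. By the Cauchy formula, the $L^1$ distance from $Z$ to $\g$ is at most $C\|\bar\partial Z\|_1$. Therefore
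\[
 |d\sigma_Z|_x\leq C\|\mu\|_\infty\,\nu_x(\Omega_Y).
\]
If $x$ lies in the $X$-end at distance $t$ from the convex core, then a support plane separates it from $\Omega_Y$, and $\nu_x(\Omega_Y)\leq Ce^{-2t}$. The $t$-neighborhood of the core has finite volume $O(e^{2t})$. Both assertions follow.
\end{proof}

\begin{proposition}\label{split}
Let $e$ be an $L$-collar in $Q(X,Y)$, and let $e_1,e_2,\ldots$ be disjoint $L$-collars on its $X$-side. Every tangent vector $w$ satisfies
\[
 |w_Y|_e^2+\sum_j|w_Y|_{e_j}^2\leq C(L)\,|w|_e^2 .
\]
The same holds with $X$ and $Y$ interchanged.
\end{proposition}

\begin{proof}
Let $\sigma_X$ and $\sigma_Y$ be the visual potentials of $w_X$ and $w_Y$. Let $\sigma$ be the potential of $w$ from Lemma \ref{local}(b). After adding a constant to $\sigma$, the map $s=\sigma_X+\sigma_Y-\sigma$ is a section of $E$.

We first check that $s$ is square-integrable on each neighborhood of bounded radius of the core. Only the cusps matter, so let $z\mapsto z+1$ be peripheral. In its horoball $\sigma$ is constant, so $s$ is the visual average of a periodic vector field with bounded $\bar\partial$-derivative. Such a field vanishes at $\infty$ and is $O(|z|\log|z|)$ there. Near the core, at Euclidean height $h$, this gives $|s|=O(\log h)$. The volume element there is $O(h^{-2}dh)$, so $s$ is square-integrable.

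Let $\chi$ be the function on $M^0$ equal to $0$ on the $X$-side of $e$, to $1$ on the $Y$-side, and affine in the parameter of $[0,1]$ on the collar. Extend it to a locally Lipschitz function on $M$. Choose $t_0$ so that the collar lies within distance $t_0$ of the core. Let $\kappa$ be a Lipschitz cutoff which equals $1$ beyond distance $t_0+1$ in the $Y$-end and is supported beyond distance $t_0$ in that end. Put
\[
 \eta=d(\sigma_Y-\kappa s)-\chi\,d\sigma .
\]
Far out in the $X$-end, $\eta=d\sigma_Y$. Far out in the $Y$-end, $\eta=-d\sigma_X$. By Lemma \ref{thin} and the previous paragraph, $\eta\in L^2$. We need no bound on its norm.

The form $d\eta=-d\chi\wedge d\sigma$ is supported on the collar and has norm at most $C|w|_e$. By Theorem \ref{gap}, $d\eta=d\xi$ with $\|\xi\|_2\leq C|w|_e$. By the same theorem, $\eta-\xi$ is the differential of a section of $E$. Thus $\xi+\chi\,d\sigma$ is the differential of a potential of $w_Y$. Its $L^2$ norm on the union of the collar and its $X$-side is at most $C|w|_e$. Now apply Lemma \ref{local}(a).
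\end{proof}

The same construction extends Kapovich's theorem to surfaces with punctures.

\begin{proposition}\label{hyp}
The fixed point $M_\psi$ of $\psi$ is hyperbolic. Its stable and unstable manifolds $W^s$ and $W^u$ have dimension $d$, and $\hol|_{P(Y)}$ is transverse to $W^s$ at $p(Y)$.
\end{proposition}

\begin{proof}
Choose a collar in $M_\psi$ whose translates by the cyclic deck group are disjoint. These translates have markings $\psi^k$, $k\in\mathbb Z$. Given $w$, define $\sigma$ and $\chi$ as above, and solve $d\xi=d\chi\wedge d\sigma$ with $\xi\in L^2$. The closed forms $\chi\,d\sigma-\xi$ and $(1-\chi)d\sigma+\xi$ are square-integrable on opposite sides of the collar. Their classes add up to $w$.

The proof of Lemma \ref{local}(a) applies to all classes in $H^1(\Gamma,\g)$. So one of the two classes tends to zero under forward iteration of $\psi$, and the other under backward iteration. The derivatives of the squared peripheral traces are only permuted by $\psi$, so they vanish on both classes. Hence both classes are tangent to $V$. Since $w$ was arbitrary, $D\psi$ has no eigenvalue of modulus one.

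Because $\hol$ is locally biholomorphic, $Y\mapsto M_Y=\hol(p(Y))$ is an immersion into $W^s$. Thus $\dim W^s\geq d$, and likewise $\dim W^u\geq d$, so both dimensions equal $d$. Finally, the fiber $P(Y)$ is transverse to the section $p$.
\end{proof}

\section{Change of slice. Proof of Theorem A and Corollary \ref{dimone}}

Choose holomorphic coordinates $(u,v)\in\C^d\times\C^d$ at $M_\psi$ in which the local unstable and stable manifolds are $\{v=0\}$ and $\{u=0\}$. By the Poincar\'e--Dulac theorem \cite[Appendix]{rr} we may assume $\psi(u,0)=(A(u),0)$, where $A$ is a polynomial automorphism and $A^{-n}\to0$ locally uniformly on $\C^d$. When $d=1$, $A$ is linear.

We use adapted norms and a small neighborhood $\mathcal U=\{|u|<r,\ |v|<r\}$. There is then $\theta<1$ such that $|A^{-1}(u)|\leq\theta|u|$ for $|u|<r$, and such that $(u',v')=\psi(u,v)$ satisfies
\begin{equation}\label{adapted}
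 |v'|\leq\theta|v|,\qquad \|\partial_vv'\|\leq\theta,\qquad\|\partial_uv'\|\leq C|v|\qquad\text{on }\mathcal U .
\end{equation}

The formula $\iota(u)=\psi^m(A^{-m}u,0)$, with $m$ large, defines an injective immersion of $\C^d$ onto $W^u$. Put $\beta_\infty(X)=\iota^{-1}(M^X)$. By Theorem \ref{limits}, this map is holomorphic and injective, and $\beta_\infty\circ\psi=A\circ\beta_\infty$.

Fix $Y$ and a smooth compact path $\mathcal Y$ from $Y$ to $\psi Y$. For $Y'\in\mathcal Y$ and $n$ large, let $N_n(Y')$ be the component of $P(Y')\cap(\psi^n\circ\hol)^{-1}(\mathcal U)$ containing $p(Y')$. By Proposition \ref{hyp} and the inclination lemma, the following holds for $n\geq n_0$, uniformly in $Y'$:
\begin{itemize}
\item $\psi^n\circ\hol$ maps $N_n(Y')$ biholomorphically onto a graph $v=\Phi_{n,Y'}(u)$ over $\{|u|<r\}$;
\item $|\Phi_{n,Y'}|\leq C\theta^n$, and $D\Phi_{n,Y'}\to0$;
\item $N_{n+1}(Y')$ consists of the points of $N_n(Y')$ whose next iterate stays in $\mathcal U$.
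\end{itemize}
Let $u_{n,Y'}$ be the $u$-coordinate of $\psi^n\circ\hol$ on $N_n(Y')$, and put
\[
 U_n(X,Y')=u_{n,Y'}\big(\beta_{Y'}(\psi^{-n}X)\big).
\]
Where it is defined, this is the $u$-coordinate of $Q(X,\psi^nY')$. By equivariance,
\begin{equation}\label{shift}
 U_{n+1}(X,Y)=U_n(X,\psi Y),
\end{equation}
and the two sides have the same domain.

\claim{1} Wherever $U_n$ is defined, $\|\partial_{Y'}U_n\|\leq C\theta^n$.
\medskip

Let $w$ be the derivative of $Q(\psi^{-n}X,Y')$ along a unit vector at $Y'$. By \eqref{nehari}, $|w|\leq C$. For $n_0\leq k\leq n$, the vector $w_k=D\psi^k(w)=(\dot u_k,\dot v_k)$ is based on the graph of $\Phi_{k,Y'}$.

The vector $\tilde w_k=(\dot u_k,D\Phi_{k,Y'}\,\dot u_k)$ is tangent to that graph, so it changes only $X$. Hence $w_k=(w_k-\tilde w_k)_Y$. Quasi-Fuchsian groups in $\mathcal U$ have uniform collars, so Proposition \ref{split} gives
\[
 |\dot u_k|\leq C\big(|\dot v_k|+\|D\Phi_{k,Y'}\|\,|\dot u_k|\big).
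\]
After increasing $n_0$, we obtain $|\dot u_k|\leq C|\dot v_k|$. Now \eqref{adapted} yields $|\dot v_{k+1}|\leq(\theta+C\theta^k)|\dot v_k|$. Thus $|\dot v_n|\leq C\theta^n$, and so $|\dot u_n|\leq C\theta^n$.

\claim{2} There is $n_1$ such that the following holds. Suppose that $|\beta_\infty(X)|\leq r/4$, or that $U_m(X,Y)$ is defined and has norm at most $r/3$ for some $m\geq n_1$. Then, for all $n\geq n_1$, $U_n(X,Y)$ is defined and $|U_n(X,Y)-\beta_\infty(X)|\leq C\theta^n$.
\medskip

Suppose $U_n(X,\cdot)$ has norm at most $r/2$ at one point of $\mathcal Y$. It can cease to be defined along $\mathcal Y$ only if its norm approaches $r$, and Claim 1 excludes this for large $n$. So, by \eqref{shift}, if one of $U_n(X,Y)$ and $U_{n+1}(X,Y)$ is defined with norm at most $r/2$, then both are defined and they differ by at most $C\theta^n$. Under the second hypothesis we sum these differences. The limit is $\beta_\infty(X)$, by Theorem \ref{limits}.

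Now assume the first hypothesis. Since $\beta_Y(\psi^{-j}X)\to p(Y)$, the second hypothesis holds for $\psi^{-j}X$ when $j$ is large. For such a $j$ and for $0\leq i\leq j$, the points $\psi^iQ(\psi^{-j}X,\psi^nY)$ converge to $(A^{i-j}\beta_\infty(X),0)\in\mathcal U$ as $n\to\infty$. Hence $U_{n+j}(X,Y)$ is defined and has norm at most $r/3$ for large $n$. This reduces the first case to the second.

\medskip
It remains to replace the charts $u_n=u_{n,Y}$ by magnifications of a single chart. Let $g=A^{-1}$ and $g_n=u_n\circ u_{n+1}^{-1}$. The value $g_n(u)$ is the first coordinate of $\psi^{-1}(u,\Phi_{n+1,Y}(u))$. So $g_n(0)=0$ and $|g_n-g|\leq C\theta^n$.

\claim{3} For large $n$ there are holomorphic maps $h_n$, defined on a fixed ball and fixing $0$, which converge exponentially to the identity and satisfy $h_n\circ g_n=g\circ h_{n+1}$.
\medskip

We may replace $g_n$ by $k_n\circ g_n\circ k_{n+1}^{-1}$ whenever the maps $k_n$ fix $0$ and tend to the identity exponentially. Suppose $g_n-g=e_n+O(|u|^{j+1})$, with $e_n$ homogeneous of degree $j\geq1$. Taking $k_n=\mathrm{id}+H_n$, with $H_n$ homogeneous of degree $j$, removes $e_n$ provided that
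\[
 H_{n+1}=Dg(0)^{-1}\big(H_n\circ Dg_n(0)+e_n\big).
\]
This has the form $H_{n+1}=\mathcal AH_n+\mathcal E_nH_n+e_n'$, where $\mathcal A$ is a fixed linear operator, and the operators $\mathcal E_n$ and vectors $e_n'$ are exponentially small.

Choose $\tau<1$ close to $1$ and different from the moduli of the eigenvalues of $\mathcal A$. The equation $H_{n+1}=\mathcal AH_n+e'_n$ has a bounded solution operator on sequences that are $O(\tau^n)$: sum from the initial index on the generalized eigenspaces of modulus less than $\tau$, and from infinity on the others. If the initial index is large, the term $\mathcal E_nH_n$ is absorbed by a Neumann series.

After finitely many such steps we have $|g_n(u)-g(u)|\leq C\tau^n|u|^j$ on a small ball, with $j$ as large as we wish. There, $|g_n(u)|\leq\theta_1|u|$ for a fixed $\theta_1<1$, and $A$ has a Lipschitz constant $K$. Choose $j$ with $K\theta_1^j<1$. Start with $h_n=\mathrm{id}$ at a large index and define $h_{n+1}=A\circ h_n\circ g_n$. By induction,
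\[
 |h_n(u)-u|\leq\epsilon_n|u|^j,\qquad\epsilon_{n+1}\leq K\theta_1^j\epsilon_n+C\tau^n .
\]
So $\epsilon_n\to0$ exponentially, which proves the claim.

\medskip
By Claim 3, the chart $\Theta=A^{-n}\circ h_n\circ u_n$ does not depend on $n$, except that its domain shrinks. Let $N$ be its domain for one large index. There is a fixed ball about $0$ that is contained in the image of every $h_n\circ u_n=A^n\circ\Theta$. Since $\Theta$ is injective, any point of $N$ that $A^n\circ\Theta$ maps into this ball lies in the domain of $h_n\circ u_n$. Claims 2 and 3 therefore give statement (a) for small $R$. The general case follows from the identity $\beta_n=A^m\circ\beta_{n-m}\circ\psi^{-m}$, with $m$ depending only on $R$.

For (b), recall that $\beta_\infty$ and $\beta_Y$ are homeomorphisms onto open sets. So $\partial B_\infty$ and $\partial B_Y$ consist of the limits of images of sequences that leave every compact subset of $T$. Apply (a) along such sequences. This completes the proof of Theorem A. \qed

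\subsubsection*{Proof of Corollary \ref{dimone}}
Let $z=\beta_\infty(X)$ and $z'=\Theta(\beta_Y(X))$, and suppose that one of them is small. Choose $n$ so that multiplication by $\Lambda^n$ brings that one to a size comparable to $1$. Theorem A(a), applied to $\psi^nX$, gives
\[
 |z-z'|\leq C\rho^n|\Lambda|^{-n}\leq C\min(|z|,|z'|)^{1+\alpha},\qquad \alpha=\min\Big(1,\frac{\log(1/\rho)}{\log|\Lambda|}\Big).
\]
Since $\Theta^{-1}(z')=p(Y)+Lz'+O(|z'|^2)$, we obtain the expansion. Passing to the boundary as above gives the tight similarities.

For the punctured torus with generators $a,b$, the traces $(x,y,z)$ of $a$, $b$ and $ab$ identify $V$, up to sign changes, with an open subset of the Markov surface $x^2+y^2+z^2=xyz$. The given mapping class acts by
\[
 (x,y,z)\mapsto\big(z,\ yz-x,\ z(yz-x)-y\big).
\]
The point $M_\psi$ has a fixed lift, because $\psi-1$ is invertible modulo $2$. The nonzero fixed points satisfy $z=x$ and $xy=x+y=3$. At these points the Jacobian matrix has determinant $1$ and trace $2xy=6$, and its eigenvalue normal to the surface is $1$. Hence $\Lambda+\Lambda^{-1}=5$. \qed

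\section{Preliminaries about punctured torus groups}

From now on $S$ is the once-punctured torus and $G=PSL_2(\mathbb Z)$. We identify $T$ and $\bar T$ with the upper and lower half-planes, and simple closed curves with vertices of the Farey graph. We need the following results.

\begin{theorem}\label{torus}
There is a universal constant $L$ such that the following hold.
\begin{enumerate}[\rm (a)]
\item The map $Q$ extends continuously to all pairs in the product of the closed half-planes, other than pairs of equal boundary points. Each $\partial B_Y$ is a Jordan curve \cite{min}.
\item If $t=|\re X-\re Y|\geq L$, the trace $x$ of the curve $\infty$ in $Q(X,Y)$ satisfies $|x^2-4|\leq L/t^2$ (a consequence of the Pivot Theorem \cite{min}).
\item For each $(X,Y)$ there is a Farey geodesic $s_0,\ldots,s_n$ from a curve of length at most $L$ on $Y$ to a curve of length at most $L$ on $X$, with the following property. The manifold $Q(X,Y)$ contains disjoint $L$-collars $e_1,\ldots,e_n$, ordered from the $Y$-end to the $X$-end, and the marking $\varphi_k$ of $e_k$ takes $(s_{k-1},s_k)$ to $(0,\infty)$.
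\end{enumerate}
\end{theorem}

Part (c) follows from the Bilipschitz Model Theorem \cite{bcm}. The collars are the middle parts of the internal blocks of the model.

The next lemma says that the affine coordinate of $P(Y)$ has bounded nonlinearity in each of these markings. We compute derivatives in trace coordinates. Fix $Y$, and a closed arc $J\subset\partial T$ that avoids the finitely many curves of length at most $L$ on $Y$.

\begin{lemma}\label{nonlin}
For all $X$ in a neighborhood of $J$ and all $1\leq k\leq n$, the map $h_k=\varphi_k\circ\hol:P(Y)\to V$ satisfies $|h_k''|\leq C|h_k'|^2$ at $\beta_Y(X)$. The constant depends only on $Y$ and $J$.
\end{lemma}

\begin{proof}
The points $\varphi_kQ(X,Y)$ lie in a fixed compact set, so we can work in finitely many charts. Let $g_k=\varphi_{k+1}\varphi_k^{-1}$. We first show that
\begin{equation}\label{twist}
 \|D^2g_k\|\leq C\|Dg_k\|^2\quad\text{at }\varphi_kQ(X,Y).
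\end{equation}
This inequality does not depend on the charts. Up to a fixed mapping class, $g_k$ is the $a$-th power of a left or right Dehn twist about the curve $\infty$. By compactness we may assume that $a$ is large.

The path $(s_i)$ is a geodesic. So, in the marking $\varphi_k$, its endpoints lie within distance $1$ of $0$ and of $\pm a$. By Theorem \ref{torus}(b), after a sign change, $x=2\cosh\ell$ with $|\ell|\leq C/a$. Near such points $(x,y)$ is a chart. Indeed, $t=z-xy/2$ satisfies $t^2=(x^2/4-1)y^2-x^2$, so $t$ is a holomorphic function of $(x,y)$ of modulus close to $2$. In this chart the twist fixes $x$ and sends $y$ to
\[
 y_a=y\cosh a\ell\pm t\,\frac{\sinh a\ell}{\sinh\ell}.
\]
On a polydisk of radii $a^{-2}$ and $1$ about our point, $y_a=O(a)$. By Cauchy's estimates its second derivatives are $O(a^5)$. At the point itself $y_a$ is bounded, so $\sinh a\ell=O(|\ell|)$ and $|\cosh a\ell|$ is close to $1$. Therefore
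\[
 |\partial_xy_a|\geq\left|t\,\frac{a\cosh a\ell\,\sinh\ell-\sinh a\ell\,\cosh\ell}{2\sinh^3\ell}\right|-Ca^2\geq ca^3 .
\]
This proves \eqref{twist}.

The vector $h_k'$ changes only $X$. By Proposition \ref{split}, $\sum_{i\leq k}|h_i'|^2\leq C|h_k'|^2$ for every $k$. So these partial sums grow geometrically, and there is $\tau<1$ with
\[
 |h_i'|\leq C\tau^{k-i}|h_k'|\qquad(i\leq k).
\]
Now split an arbitrary vector at the $i$-th point as in Proposition \ref{split}. Its $Y$-part stays bounded at all later points, and its $X$-part is a multiple of $h_i'$. Hence
\[
 \|D(g_{k-1}\circ\cdots\circ g_i)\|\leq C|h_k'|/|h_i'| .
\]
Together with \eqref{twist}, this gives $|D^2g_i(h_i',h_i')|\leq C|h'_{i+1}|^2$.

Since $X$ is near $J$, the vertex $s_n$ stays away from $s_0$ on $\partial T$. So the edge $(s_0,s_1)$ belongs to a finite set. Thus $h_1$ is one of finitely many immersions of a neighborhood of $\overline{B_Y}$, and $|h_1''|\leq C|h_1'|^2$. The chain rule now gives
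\[
 |h_k''|\leq C\frac{|h_k'|}{|h_1'|}|h_1''|+C\sum_{i<k}\frac{|h_k'|}{|h_{i+1}'|}|h_{i+1}'|^2\leq C|h_k'|\sum_{i\leq k}|h_i'|\leq C|h_k'|^2 .\qedhere
\]
\end{proof}

\section{Dimension of the boundary. Proof of Theorem B}

We now identify $T$ with the unit disk $\D$ by a M\"obius map. By Theorem \ref{torus}(a), $\beta=\beta_Y$ extends to a homeomorphism of the closed disk. It suffices to prove that $\dim\beta(J)>1$ for every nondegenerate arc $J$ as in Lemma \ref{nonlin}.

For a univalent map $f$ of $\D$ and $\gamma\in G$, put
\[
 D_f(\gamma)=|(f\circ\gamma)'(0)|,\qquad f_\gamma=\frac{f\circ\gamma-f(\gamma(0))}{(f\circ\gamma)'(0)} .
\]
Let $\mathcal F$ be the set of locally uniform limits of the maps $\beta_{\gamma_j}$, over all sequences with $\gamma_j(0)\to J$. It is a compact family of normalized univalent maps, invariant under $f\mapsto f_\gamma$. We show that none of these blow-ups is flat. We then use this to build a Cantor set of dimension greater than one.

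\claim{1} The family $\mathcal F$ contains no M\"obius map.
\medskip

Suppose $\beta_{\gamma_j}\to f$ with $f$ M\"obius. We may assume that $Y_j=\gamma_j^{-1}Y$ converges to a point of $\partial\bar T$. The points obtained from such sequences form a closed $G$-invariant set, which is therefore the whole circle. So we may assume that $Y_j$ tends to the attracting fixed point of $\psi=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. By Theorem \ref{torus}(a),
\[
 Q(X,Y_j)\to M^X=\iota(\beta_\infty(X))\quad\text{locally uniformly in }X.
\]

Choose two Farey edges that cross the axis of $\psi$ and have no common vertex. For $X$ close to the repelling fixed point of $\psi$ and $j$ large, both edges separate the short curves of $X$ from those of $Y_j$. A Farey geodesic between such curves contains a subpath joining the two edges, and there are only finitely many such subpaths. Hence one of the markings $\varphi_k$ of $Q(\gamma_jX,Y)$ differs from $\gamma_j^{-1}$ by an element of a fixed finite set.

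It follows that $\gamma_j^{-1}\circ\hol$ satisfies the inequality of Lemma \ref{nonlin} at $\beta(\gamma_jX)$. That inequality is invariant under affine changes of the variable, so we can let $j\to\infty$. The map $h=\iota\circ\beta_\infty\circ f^{-1}$ therefore satisfies $|h''|\leq C|h'|^2$ at $f(X)$. Since $\iota$ is an immersion at $0$, the map $F=f\circ\beta_\infty^{-1}$ satisfies $|F''/F'|\leq C$ at $\beta_\infty(X)$, for all $X$ near the repelling fixed point.

Consequently the nonlinearity of $z\mapsto F(\Lambda^{-n}z)$ tends to zero locally uniformly on $B_\infty$, and so does its Schwarzian derivative. But $F(\Lambda^{-n}\beta_\infty)=f\circ\psi^{-n}$ is M\"obius for every $n$. So $\beta_\infty$ is M\"obius. It conjugates $\psi$ to $z\mapsto\Lambda z$, which forces $\Lambda=(7+3\sqrt5)/2$. This contradicts Corollary \ref{dimone}.

\claim{2} There is $R\geq1$ such that, for every $f\in\mathcal F$ and all large $t$,
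\[
 \sum\big\{D_f(\gamma):\ |\dist(0,\gamma(0))-t|\leq R,\ |f(\gamma(0))|\leq R\big\}\geq ce^{c\sqrt t}.
\]
Here $\dist$ is the hyperbolic distance.
\medskip

Let $b=\log f'$, so that the Schwarzian derivative of $f$ is $b''-(b')^2/2$. By Claim 1 and compactness, its hyperbolic norm is at least $c$ somewhere within distance $1$ of each point $\gamma(0)$. By Cauchy's estimates, $\int|b'|^2\,dx\,dy\geq c$ over the hyperbolic disk of radius $2$ about $\gamma(0)$.

The number of orbit points within distance $t$ of $0$ is asymptotic to a multiple of $e^t$, and large circles equidistribute in $\D/G$ \cite{em}. Let $m_t$ be normalized length on the circle of hyperbolic radius $t$ about $0$. Green's formula gives
\[
 \int(\re b)^2\,dm_t\geq c\sum_{\dist(0,\gamma(0))\leq t-3}(1-|\gamma(0)|)\geq ct .
\]
On the other hand $\int\re b\,dm_t=0$, and $\int|b|^4dm_t\leq Ct^2$ by Makarov's inequality for Bloch functions \cite[Chapter 8]{pom}. The H\"older and Paley--Zygmund inequalities now show that $\re b\geq c\sqrt t$ on a set of $m_t$-measure at least some $c_1>0$.

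Normalized univalent maps are bounded in $H^{1/4}$, so $|f|\leq C$ outside a set of measure $c_1/4$. By equidistribution, all points outside another set of measure $c_1/4$ are within bounded distance of the orbit of $0$. At least $ce^t$ orbit points are needed to approximate the remaining set in this way. By Koebe's theorem, each of them has $|f(\gamma(0))|\leq C$ and $D_f(\gamma)\geq ce^{-t+c\sqrt t}$. This proves the claim.

\claim{3} For each $f\in\mathcal F$ there is a finite set $G_f\subset G$ with $D_f(\gamma)<1/2$ on $G_f$ and $\sum_{G_f}D_f(\gamma)>2$, such that the closed disks
\[
 \overline B\big(f(\gamma(0)),\,2RD_f(\gamma)\big),\qquad\gamma\in G_f,
\]
are disjoint and contained in $B(0,2R)$.
\medskip

The values $D_f(\gamma)$ found in the proof of Claim 2 lie between $ce^{-t}$ and $C$. So they fall into $O(t)$ dyadic ranges, and one range $[\epsilon,2\epsilon]$ contributes at least $ce^{c\sqrt t}/t$ to the sum. By Koebe's theorem, the distinct points $f(\gamma(0))$ in that range are $c\epsilon$-separated. There are thus at most $C\epsilon^{-2}$ of them, which shows that $\epsilon\to0$ as $t\to\infty$. We can select a $10R\epsilon$-separated subfamily and lose only a constant factor in the sum. For large $t$ this subfamily has the required properties.

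\medskip
The conditions in Claim 3 are open in $f$. By compactness, finitely many sets $G_f$ serve for all normalized univalent maps in a neighborhood $\mathcal N$ of $\mathcal F$. We may also arrange that the radii and the gaps between the disks are bounded below on $\mathcal N$. Hence there is $\delta>1$ such that $\sum_{G_f}D_f(\gamma)^\delta\geq1$ for all $f\in\mathcal N$.

To $\gamma\in G$ we attach the closed disk $\Delta_\gamma$ with center $\beta(\gamma(0))$ and radius $2RD_\beta(\gamma)$. If $f=\beta_\gamma$ lies in $\mathcal N$, the \emph{children} of $\gamma$ are the elements $\gamma\gamma'$ with $\gamma'\in G_f$. Their disks are disjoint and lie in $\Delta_\gamma$.

Start from an element $\gamma_0$ with $\gamma_0(0)$ very close to an interior point of $J$. The center of every descendant lies in the small disk $\Delta_{\gamma_0}$. As $\beta$ is a homeomorphism of the closed disk, every descendant $\gamma$ has $\gamma(0)$ close to $J$. So $\beta_\gamma\in\mathcal N$, and the construction never stops. The nested disks define a Cantor set. It lies in $\beta(J)$, because $D_\beta(\gamma)$ is comparable to the distance from $\beta(\gamma(0))$ to $\partial B_Y$.

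Give $\Delta_{\gamma_0}$ unit mass, and divide the mass of each disk among its children in proportion to $D_\beta^\delta$. Then $\Delta_\gamma$ has mass at most $CD_\beta(\gamma)^\delta$. The radii of the children and the gaps between them are comparable to the radius of the parent. So every disk of radius $\epsilon$ has mass at most $C\epsilon^\delta$. By the mass distribution principle, $\dim\beta(J)\geq\delta>1$. \qed

\end{document}
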